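\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\H{{\mathbb H}}
\def\LL{{\mathcal L}}
\def\HH{{\mathcal H}}
\def\EE{{\mathcal E}}
\def\QQ{{\mathcal Q}}
\def\NN{{\mathcal N}}
\def\RR{{\mathcal R}}
\def\VV{{\mathcal V}}
\def\SS{{\mathcal S}}
\def\ns{{\mathsf s}}
\def\nl{{\mathsf l}}
\def\pp{{\mathbf p}}
\def\ep{\varepsilon}
\def\lo{{\rm lo}}
\def\hi{{\rm hi}}
\def\loc{{\rm loc}}
\def\pair#1#2{\langle#1,#2\rangle}

\begin{document}
\title{Failure of scattering for the defocusing energy-critical wave equation with the full Laplacian on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\renewcommand{\thefootnote}{}
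\footnotetext{{\em Keywords:} energy-critical wave equation, scattering, Strichartz inequalities, full Laplacian, Heisenberg group.

{\em Mathematics Subject Classification}: 35L71, 35B40, 35R03, 22E25.}}

\begin{abstract}
We consider complex-valued solutions of the defocusing quintic wave equation with the full Laplacian on the three-dimensional Heisenberg group. The Strichartz inequalities of Furioli, Melzi and Veneruso imply that solutions of small energy scatter. We prove that at every energy larger than $3\pi^2/2$ there is a solution, global for positive times, which does not scatter. It is asymptotic to the sum of a free wave and of a solitary wave which travels along the centre of the group and widens slightly more slowly than $\sqrt t$. This is in contrast with the Euclidean theory of Bahouri, G\'erard and Shatah, in which all solutions of finite energy scatter.
\end{abstract}

\section{Introduction}

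This paper is concerned with the behaviour for large times of the solutions $u:\R\times\H_1\to\C$ of the Cauchy problem
\begin{equation}\label{cau}
\begin{cases}
\partial_t^2u+\LL u+|u|^4u=0,\\
(u,\partial_tu)(0)\in\HH=\dot H^1\times L^2 .
\end{cases}
\end{equation}
Here $\LL\ge0$ is the full Laplacian on the Heisenberg group $\H_1$ (see Section~\ref{pre}), and $\dot H^1$ is normed by $\|\LL^{1/2}u\|_2$. The equation is defocusing, and it is energy-critical because $\LL$ is elliptic on a manifold of dimension three. By a solution we mean a function with $(u,\partial_tu)$ continuous in $\HH$ which belongs to $S(J)=L^5(J,L^{10}(\H_1))$ for every compact interval $J$. Solutions conserve the energy
\[
E(u)=\int_{\H_1}\tfrac12|\partial_tu|^2+\tfrac12|\LL^{1/2}u|^2+\tfrac16|u|^6 .
\]
A \emph{free wave} is a solution of $\partial_t^2v+\LL v=0$ with data in $\HH$. We say that $u$ \emph{scatters} if $(u-v,\partial_tu-\partial_tv)\to0$ in $\HH$ as $t\to+\infty$ for some free wave $v$.

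Strichartz inequalities for the wave equation on the Heisenberg group were obtained by Bahouri, G\'erard and Xu \cite{BGX} for the Kohn-Laplacian, and by Furioli, Melzi and Veneruso \cite{FMV} for the full Laplacian. Extensions to H-type groups are in \cite{DH,LS}. The case $n=1$, $(p,r)=(5,10)$ of \cite[Corollary 3]{FMV}, which is a vertex of the admissible region, states that for every interval $I\ni0$
\begin{equation}\label{str}
\|u\|_{S(I)}\le C\big(\|(u,\partial_tu)(0)\|_{\HH}+\|\partial_t^2u+\LL u\|_{L^1(I,L^2)}\big),
\end{equation}
with $C$ independent of $I$. This is exactly the inequality on which the theory of the quintic equation in $\R^3$ rests. A contraction argument in $S(\R)$ gives at once the following

\begin{prop}\label{small}
Solutions of \eqref{cau} with sufficiently small energy are global and scatter.
\end{prop}

In $\R^3$ no smallness is needed. Global existence is due to Grillakis \cite{Gr} and Shatah and Struwe \cite{SS} (see \cite{Ka} for variable coefficients). Scattering of all finite energy solutions was proved by Bahouri and Shatah \cite{BS} and Bahouri and G\'erard \cite{BG}. It also holds on hyperbolic space \cite{LOS}. One could expect the same on $\H_1$, which is homogeneous, has no bounded geodesics and satisfies \eqref{str} globally in time without loss of derivatives. Our main result shows that this is false.

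Let $Q(y)=3^{1/4}\cosh(2y)^{-1/2}$, the even positive solution in $H^1(\R)$ of $Q''-Q+Q^5=0$. For $\lambda_*>0$ put
\[
\omega_*=\sqrt{4\lambda_*+\lambda_*^2},\qquad c=\frac{\lambda_*+2}{\omega_*},\qquad
\kappa=\sqrt{2/\omega_*^3},\qquad \nu=(6\omega_*)^{1/4}.
\]
Throughout the paper $\eta=10^{-5}$ and $\alpha=(1-\eta)/2$.

\begin{theo}\label{main}
Let $\lambda_*>0$ and $E'>0$. There exist $t_0>0$, a radial solution $u$ of the equation in \eqref{cau} on $[t_0,+\infty)$, a free wave $v$ of energy $E'$ and a real function $\theta$ such that, with
\[
U(t,z,s)=\nu\,e^{i\theta(t)+i\lambda_*s}\,e^{-\lambda_*|z|^2}\;t^{-\alpha/2}\,Q\Big(\frac{s+ct}{\kappa\,t^\alpha}\Big),
\]
we have
\[
\lim_{t\to+\infty}\big\|\big(u-v-U,\ \partial_tu-\partial_tv-i\omega_*U\big)(t)\big\|_{\HH}=0 .
\]
The solution $u$ does not scatter, it does not belong to $S([t_0,+\infty))$, and
\[
E(u)=E'+\tfrac{3\pi^2}{2}\sqrt{1+4/\lambda_*}.
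\]
\end{theo}

Taking $\lambda_*$ large and translating in time, we obtain

\begin{coro}\label{cor}
For every $E>3\pi^2/2$ the problem \eqref{cau} has a solution on $[0,+\infty)$ with energy $E$ which does not scatter.
\end{coro}

The reason lies in the phase function $\sqrt{4\lambda+\lambda^2}$, which governs the examples of optimal decay in \cite[Section 6]{FMV}. This function is concave. As a consequence, the envelope of a long wave packet of the \emph{defocusing} equation obeys approximately the \emph{focusing} mass-critical Schr\"odinger equation on the line, whose ground state is $Q$. This change of sign is familiar for water waves and related models \cite{ZDP}. Schr\"odinger limits at large scales appear in scattering theory in \cite{KSV,HP}, where they have the same sign as the original equation. The part of the spectrum that we use also carries the travelling waves of the focusing Schr\"odinger equation on $\H_1$ studied by Gassot \cite{Ga}.

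The approximation by itself only gives solutions which live for a long finite time. To go beyond it, we let the soliton widen like $t^\alpha$. Then the errors are summable, while $\alpha<1/2$ still prevents scattering. Such a motion needs a small inward force at all times. We produce it by a free wave $v$ of finite energy whose rays cross the soliton one after another, more and more slowly. On average, $v$ adds a small cubic term to the equation of the envelope.

Several tools come from the theory of blow-up. The construction backwards in time goes back to Merle \cite{Me}. The Lyapunov functional is a variant of that of Rapha\"el and Szeftel \cite{RS}, and the topological choice of parameters follows \cite{CMM}. The effect of a lower order power on a soliton of critical mass was studied in \cite{LMR}, and the use of a prescribed radiation to drive a soliton appears in \cite{JLR}.

The wave $v$ is built in Section~\ref{drive}. Section~\ref{dec} sets up a decomposition of $u$, which is estimated in Sections~\ref{env} and~\ref{rem}. Theorem~\ref{main} is proved in Section~\ref{proof}, and its scope is discussed in Section~\ref{sharp}.

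\section{Notation and preliminaries}\label{pre}

We fix $\lambda_*$ and $E'$. The notation $A\lesssim B$ means $A\le CB$, where $C$ may depend on these two numbers. We put $f(u)=|u|^4u$, $D=-i\partial_x$ and $\pair gh={\rm Re}\int g\bar h$. The function $\chi\in C^\infty(\R)$ is even, non-increasing on $\R_+$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

\medskip\noindent\textit{The group.}
We write the points of $\H_1$ as $(z,s)$, $z=z_1+iz_2$, and
\[
\LL=-(\partial_{z_1}+2z_2\partial_s)^2-(\partial_{z_2}-2z_1\partial_s)^2-\partial_s^2,\qquad \Omega=\sqrt\LL .
\]
All functions on $\H_1$ will be radial, that is, functions of $(|z|,s)$. Let $L_m$ be the Laguerre polynomials and $e_{m,\lambda}=e^{i\lambda s}e^{-|\lambda||z|^2}L_m(2|\lambda||z|^2)$, so that $|e_{m,\lambda}|\le1$. With $\hat F(m,\lambda)=\int F\,\overline{e_{m,\lambda}}$ one has (see \cite[Section 2]{FMV})
\[
F=\frac1{\pi^2}\sum_{m\ge0}\int_\R\hat F(m,\lambda)\,e_{m,\lambda}|\lambda|\,d\lambda,\qquad
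\|F\|_2^2=\frac1{\pi^2}\sum_{m\ge0}\int_\R|\hat F(m,\lambda)|^2|\lambda|\,d\lambda .
\]
The operator $\Omega$ acts as multiplication by $\omega_m(\lambda)=(4(2m+1)|\lambda|+\lambda^2)^{1/2}$, and
\begin{equation}\label{vel}
|\omega_m'(\lambda)|=\frac12\Big(\frac{\omega_m}{|\lambda|}+\frac{|\lambda|}{\omega_m}\Big),\qquad
\omega_0(\lambda_*)=\omega_*,\quad\omega_0'(\lambda_*)=c,\quad\omega_0''(\lambda_*)=-2\kappa^2 .
\end{equation}
We denote by $P_0$ the orthogonal projection onto $m=0$. In terms of $u^\pm=\frac12(u\mp i\Omega^{-1}\partial_tu)$, equation \eqref{cau} reads
\begin{equation}\label{half}
(\partial_t\mp i\Omega)u^\pm=\pm\frac i{2\Omega}f(u),\qquad u=u^++u^- .
\end{equation}
We also write $\|u\|_\HH=\|\Omega u^+\|_2+\|\Omega u^-\|_2$.

\medskip\noindent\textit{Envelopes.}
Fix a small $\xi_0>0$. If $A(t,x)$, $x\in\R$, has spectrum in $|\xi|\le\xi_0$, we put
\[
\EE A(t,z,s)=\nu\,e^{i(\omega_*t+\lambda_*s)}e^{-\lambda_*|z|^2}\big(e^{-|z|^2D/\kappa}A\big)\Big(t,\frac{s+ct}\kappa\Big).
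\]
This is a superposition of the functions $e_{0,\lambda}$ with $\lambda=\lambda_*+\xi/\kappa$. Hence
\begin{equation}\label{E1}
(\partial_t-i\Omega)\EE A=\EE\big(\partial_t+i\varpi(D)\big)A,\qquad
\varpi(\xi)=\omega_*+\frac{c\xi}\kappa-\omega_0\Big(\lambda_*+\frac\xi\kappa\Big)=\xi^2+O(\xi^3).
\end{equation}
Moreover $\|\Omega\EE A\|_2\sim\|A\|_2$, and $\|\EE A(z,\cdot)\|_{L^p_s}\lesssim e^{-\lambda_*|z|^2/2}\|A\|_p$ for $1\le p\le\infty$, also with polynomial weights in $x$. If the spectrum of $A$ lies in $|\xi|\le\delta\le\xi_0/5$, then
\begin{equation}\label{E2}
\|P_0f(\EE A)-2\Omega\,\EE f(A)\|_2\lesssim\delta\|A\|_{10}^5 .
\end{equation}
Indeed, up to errors of this size we may omit the operators $e^{-|z|^2D/\kappa}$. Then $P_0$ maps $e^{i\lambda s}e^{-5\lambda_*|z|^2}$ to $\frac{2\lambda}{\lambda+5\lambda_*}e_{0,\lambda}$, and $\nu^4/3=2\omega_*$.

\medskip\noindent\textit{The ground state.}
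Let $\Lambda=\frac12+y\partial_y$, $L_+=-\partial_y^2+1-5Q^4$, $L_-=-\partial_y^2+1-Q^4$, and $\mathsf L\ep=L_+{\rm Re}\,\ep+iL_-{\rm Im}\,\ep$. One has $\|Q\|_2^2=\sqrt3\pi/2$ and
\begin{equation}\label{alg}
L_-Q=L_+Q'=0,\quad L_+\Lambda Q=-2Q,\quad L_-(yQ)=-2Q',\quad L_-(y^2Q)=-4\Lambda Q .
\end{equation}
By Weinstein's results \cite{W}, $\ker L_+=\R Q'$, and if $\ep\in H^1(\R)$ satisfies
\begin{equation}\label{orth}
\pair\ep{y^2Q}=\pair\ep{yQ}=\pair\ep{i\Lambda Q}=\pair\ep{iQ}=0,
\end{equation}
then
\begin{equation}\label{coer}
\|\ep\|_{H^1}^2\le C\pair{\mathsf L\ep}\ep+C\pair\ep Q^2 .
\end{equation}
Let $k_0=\|Q\|_4^4/\|yQ\|_2^2$, and let $\rho$ be the even, exponentially decaying solution of
\[
L_+\rho=Q^3+\tfrac14k_0y^2Q .
\]
The choice of $k_0$ makes the right-hand side orthogonal to $\Lambda Q$, so that $\pair\rho Q=0$ by \eqref{alg}. Finally we put
\[
G(t)=k_0^{-1}\alpha(1-\alpha)\,t^{3\alpha-2}.
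\]
Thus $\ell=t^\alpha$ solves $\ddot\ell=-k_0G/\ell^2$.

\medskip\noindent\textit{Normalized variables.}
On the interval $I_n=[2^n,2^{n+1}]$, with $n$ large, we set
\[
\ell_n=2^{n\alpha},\qquad b=b_n=2^{-n\eta},\qquad V=b^{-0.95},\qquad K=b^{-0.05},
\]
and we use the variables $\tau=t/\ell_n^2$, $y=x/\ell_n$. Envelopes are multiplied by $\ell_n^{1/2}$, source terms by $\ell_n^{5/2}$ and $G$ by $\ell_n$. Then $I_n$ has length $1/b$ and $G\sim b^2$. The normalization preserves the $L^\infty L^2$, $L^4L^\infty$ and $L^5L^{10}$ norms of envelopes, and the $L^1L^2$ norm of sources. The normalizations of adjacent intervals are equivalent. We shall use without mention that $\sum_{k\ge n}b_k^a\lesssim b_n^a$ for $a>0$.

In normalized variables we define, on a subinterval of $I_n$,
\begin{gather*}
\ns(w)=\|w\|_{L^\infty L^2}+\|w\|_{L^4L^\infty},\qquad \nl(w)=\|\langle y\rangle^{-20}w\|_{L^2L^2},\\
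\|F\|_{\mathsf A}=\|\langle y\rangle^{20}F\|_{L^2L^2},\qquad
\|F\|_{\mathsf A^{-1}}=\|\langle D_y\rangle^{-1}F\|_{\mathsf A},\qquad
\|F\|_{\mathsf B}=\|\langle y\rangle^{20}F\|_{L^1L^2},
\end{gather*}
and $P_\lo=\chi(D_y/K)$, $P_\hi=1-P_\lo$. The \emph{response} to $F$ is the solution of $iw_t+w_{xx}=F$ which vanishes for large $t$.

\begin{lem}\label{smooth}
Let $F$ vanish for $t\notin I_n$ and let $w$ be the response to $P_\hi F$. Then:
\begin{enumerate}[(i)]
\item on $I_{n-1}\cup I_n$, $\ \nl(w)\lesssim\min\{\|F\|_{\mathsf A^{-1}},\,K^{-1}\|F\|_{\mathsf A},\,\|F\|_{\mathsf B}\}$;
\item on every $I_k$, $\ \ns(w)\lesssim\min\{N^{-1/2}\|F\|_{\mathsf A},\,\|F\|_{\mathsf B}\}$ if $P_\hi F$ has spectrum in $|\xi|\gtrsim N$;
\item on $I_k$ with $k\le n-2$, $\ \nl(w)\lesssim b_n^{19}\min\{\|F\|_{\mathsf A},\|F\|_{\mathsf B}\}$.
\end{enumerate}
\end{lem}
\begin{proof}
We use the Strichartz inequalities on the line and the smoothing inequalities of \cite{KPV}:
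\[
\big\||D|^{1/2}e^{i\tau\partial^2}g\big\|_{L^\infty_yL^2_\tau}\lesssim\|g\|_2,\qquad
\Big\|D\int_\tau^\infty e^{i(\tau-\tau')\partial^2}F\,d\tau'\Big\|_{L^\infty_yL^2_\tau}\lesssim\|F\|_{L^1_yL^2_\tau}.
\]
They give (i). The dual of the first one, together with the lemma of Christ and Kiselev \cite{CK}, gives (ii). The kernel of $e^{i\tau\partial^2}P_\hi$ is $O(|\tau|^{-\infty})$ for $|y-y'|\le|\tau|/2$, by non-stationary phase. Hence $\langle y\rangle^{-20}e^{i\tau\partial^2}P_\hi\langle y\rangle^{-20}$ has norm $O(|\tau|^{-20})$ on $L^2$. In (iii) we have $|\tau-\tau'|\gtrsim1/b_n$ in the variables of $I_n$, and the weight attached to $I_k$ is smaller than that attached to $I_n$. The claim follows.
\end{proof}

\section{The driving wave}\label{drive}

Let $\gamma=\alpha-0.95\,\eta$, so that the frequency $t^{-\gamma}$ is of size $V$ in normalized variables. We define
\[
W(t,x)=\int_0^{\xi_0}\mathfrak a(\xi)\,e^{i(x\xi-t\varpi(\xi)+\Psi(\xi))}\,d\xi,\qquad \Psi'(\xi)=\xi^{-1/\gamma}\varpi'(\xi).
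\]
Here $\mathfrak a$ is smooth on $(0,+\infty)$, vanishes for $\xi\ge\xi_0$, and near $0$
\[
\mathfrak a(\xi)=c_0\,\xi^{-(3\alpha-1)/(2\gamma)},\qquad c_0^2=\frac{\alpha(1-\alpha)}{6\pi\gamma k_0}.
\]
Since $3\alpha-1-\gamma=-\eta/20$, we have $\mathfrak a\in L^2$. By \eqref{E1}, $v=\EE W$ is a free wave. As $\mathfrak a$ is arbitrary away from $0$, we can choose it so that $v$ has energy $E'$. The ray of frequency $\xi$ crosses $x=0$ at the time $t_\xi=\xi^{-1/\gamma}$. We split
\[
W=W'+W'',\qquad W'=\chi(t^{\alpha-100\eta}D)W .
\]

\begin{lem}\label{W}
Let $t\in I_n$. In normalized variables:
\begin{enumerate}[(i)]
\item $\|W\|_\infty+\|W'\|_\infty\lesssim b$, \ $\|W'\|_{10}\lesssim b^{0.805}$, \ $\|W'\|_{H^1}\lesssim b^{-100}$, \ $\|W''\|_{10}\lesssim b^{38}$;
\item for $|y|\le1/b$, the frequencies with $|\xi t^\gamma-1|\ge1/20$ contribute $O(b^\infty)$ to $W'$ and to its derivatives;
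\item for $|y|\le1/b$, $\ 6|W'|^2=G+O(b^3\langle y\rangle)$.
\end{enumerate}
\end{lem}
\begin{proof}
The phase $\Phi$ of the integral satisfies
\[
\Phi'=x+(t_\xi-t)\varpi',\qquad \Phi''=(t_\xi-t)\varpi''-\frac{t_\xi\varpi'}{\gamma\xi}\sim-(t+t_\xi),
\]
because $\gamma<1/2$ and $\xi_0$ is small. Let $W_N$ be a smooth dyadic piece of $W$, with $\xi\sim N$. Plancherel's theorem and van der Corput's lemma give, in the original variables,
\[
\|W_N\|_2^2\lesssim t_N^{-\eta/20},\qquad\|W_N\|_\infty\lesssim t_N^{(3\alpha-1)/2}(t+t_N)^{-1/2}.
\]
With $\mu=\min\{t_N/t,t/t_N\}$, these bounds become after normalization $\|W_N\|_\infty\lesssim b\mu^{0.24}$ and $\|W_N\|_{10}\lesssim b^{0.805}\mu^{0.19}$. The pieces which occur in $W''$ have $\mu\lesssim b^{198}$. Summing over $N$ we get (i).

In (ii) we have $|x|\lesssim t^{1-\gamma}/V$, hence $|\Phi'|\gtrsim(t+t_\xi)\xi$. Each integration by parts gains a factor $((t+t_\xi)\xi^2)^{-1}\le(t+t_\xi)^{-\eta}$.

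For (iii) we apply stationary phase to the remaining frequencies, with large parameter $t^{1-2\gamma}\sim b^{-2.9}$. The critical point is $t^{-\gamma}(1+O(b|y|))$, and there $\Phi''=-(2t/\gamma)(1+O(b\langle y\rangle))$. So in the original variables $|W'|^2=\pi\gamma c_0^2\,t^{3\alpha-2}(1+O(b\langle y\rangle))$.
\end{proof}

\section{Decomposition of the solution}\label{dec}

We solve \eqref{half} backwards from a large time $T$, and write the solution as
\begin{equation}\label{ansatz}
u^+=u_0+r^+,\quad u^-=r^-,\qquad u_0=\EE\big(W+\chi_t(a+w)\big),\quad\chi_t=\chi(t^{2/5}D).
\end{equation}
The function $a$ carries the soliton, $w$ is the wave scattered by it, and $r=r^++r^-$ is a remainder.

\medskip\noindent\textit{The soliton.}
Let $R=t^{\eta/10}$ and $\phi(\zeta)=\int_0^\zeta\zeta'\chi(\zeta'/R)\,d\zeta'$. Thus $\phi=\zeta^2/2$ for $|\zeta|\le R$, $\phi'$ has compact support, and $\phi''\le1$. We write
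\begin{equation}\label{mod}
a=\ell^{-1/2}e^{i\theta+iB\phi(\zeta)/2}\,(Q+\Gamma\rho+\ep)(\zeta),\qquad\zeta=\frac{x-X}\ell,\quad\Gamma=G(t)\,\ell .
\end{equation}
As long as $\ep$ and $B$ are small, the four real parameters $\ell,X,\theta,B$ are determined by the conditions \eqref{orth} and the implicit function theorem. We call $\QQ$ the right-hand side of \eqref{mod} with $\ep=0$, and we put $e=a-\QQ$ and
\[
\pp=(p_1,p_2,p_3)=\Big(\frac\ell{t^\alpha}-1,\ \frac{B}{\alpha t^{\alpha-1}\ell}-1,\ \frac X{t^\alpha}\Big).
\]
When $\pp$ is small, $B\sim b$, $\Gamma\sim b^2$, and the normalized $\QQ$ is bounded in the Schwartz space.

\medskip\noindent\textit{The equations.}
The expression
\[
\NN=f(a+W'+w)-f(a)-G|a|^2a
\]
is a polynomial in $\QQ,e,W',w$ and their conjugates. Let $\NN_\loc$ be the sum of the monomials which contain $\QQ$ or $\bar\QQ$, and $\NN_\infty=\NN-\NN_\loc$. On $I_n$, let $\Pi$ be the composition of $P_0$ with the multiplier $\chi(b^{10}\ell_n\kappa(\lambda-\lambda_*))$, and define $\RR$ by
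\[
\EE\RR=-\frac1{2\Omega}\,\Pi\big(f(u)-f(u_0)\big).
\]
We define $a$ and $w$ by the system
\begin{align}
ia_t+a_{xx}+|a|^4a+G|a|^2a&=\SS:=\RR-P_\lo\NN_\loc,\label{eqa}\\
iw_t+w_{xx}&=-P_\hi\NN_\loc-\NN_\infty .\label{eqw}
\end{align}
At $t=T$ we prescribe $\pp(T)$ and take $\theta=0$, $\ep=0$, $w=0$, $r^\pm=0$. These conditions determine the data of $u$. Local existence and continuous dependence follow by contraction, using \eqref{str} for $u$ and the space $C(H^1)$ for $(a,w)$. We write $w=w_1+w_2+w_3$, where $w_1$ is the response to $-3P_\hi(|\QQ|^4W')$ and $w_3$ is the response to $-\NN_\infty$.

The core of the proof is the following a priori estimate, in which
\[
\mathsf F(\pp)=\Big(\alpha(p_2-p_1),\ (1-\alpha)\big(1+p_2-(1+p_1)^{-2}\big),\ -\alpha p_3\Big).
\]

\begin{prop}\label{boot}
There exists $t_0$, independent of $T$, with the following property. Suppose that $t_0\le t_1<T$ and that on each interval $J=I_n\cap[t_1,T]$
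\begin{gather}
|\pp|\le b^{1/60},\label{B1}\\
\|\ep\|_{L^\infty H^1}\le b^{1.25},\quad\ns(w)\le b^{0.95},\quad\nl(w_2)\le b^{2.1},\quad\ns(w_y)+\nl(w_y)\le b^{-103},\label{B2}\\
\|r\|_{L^\infty\HH}+\|r^+\|_S+\|r^-\|_S\le b^{20}.\label{B3}
\end{gather}
Then \eqref{B2} and \eqref{B3} hold with the right-hand sides divided by $2$, and
\begin{equation}\label{ode}
\int_t^T\big|t'\dot\pp-\mathsf F(\pp)\big|\,\frac{dt'}{t'}\lesssim t^{-\eta/40},\qquad t_1\le t\le T .
\end{equation}
\end{prop}

In the next two sections we assume \eqref{B1}--\eqref{B3}. Every bound will be improved by a positive power of $b$, which absorbs the constants if $t_0$ is large. We note first that, by interpolation and Lemma~\ref{W}, the $L^5L^{10}$ norms on $J$ satisfy
\begin{equation}\label{Snorms}
\|\QQ\|\lesssim b^{-0.2},\quad\|W'\|\lesssim b^{0.6},\quad\|e\|\lesssim b^{1.05},\quad\|w\|\lesssim b^{0.95},\quad\|W''\|\lesssim b^{37}.
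\end{equation}

\section{Estimates for the envelope}\label{env}

In this section all norms are normalized and taken on $J$. An error is called \emph{negligible} if it is $O(b^5)$ in the norm under consideration.

\begin{lem}\label{source}
We have $\nl(w)\lesssim b^{1.45}$ and
\begin{equation}\label{Sest}
\|\SS\|_{L^1H^1}\lesssim b^{1.5},\qquad\int_J\Big|{\rm Im}\int\SS\bar a\,dy\Big|\,d\tau\lesssim b^{2.025}.
\end{equation}
\end{lem}
\begin{proof}
We begin with $\NN_\infty$. By Lemma~\ref{W}, $\|W'^5\|_{L^1L^2}\lesssim b^{3.025}$. The functions $W'$, $e$, $w$ are $O(b^{3/4})$ in $L^4L^\infty$. So the other quintic monomials, which contain $e$ or $w$, are $O(b^{3.95})$ in $L^1L^2$. The term $G|e|^2e$ is smaller still. The Strichartz inequalities give
\begin{equation}\label{w3}
\ns(w_3)\lesssim b^{3.025},\qquad\nl(w_3)\le b^{-1/2}\ns(w_3)\lesssim b^{2.5}.
\end{equation}
By Lemma~\ref{W}(ii), the source $|\QQ|^4W'$ has its spectrum in $\xi\sim V$ up to a negligible error, and its $\mathsf A$ norm is $O(b^{1/2})$. Lemma~\ref{smooth} gives $\nl(w_1)\lesssim b^{1/2}/V=b^{1.45}$, and the first claim follows. Part (iii) of that lemma also shows that, up to errors negligible in $\nl$,
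\begin{equation}\label{freq}
w_1\text{ has spectrum in }\{\xi\gtrsim V\},\qquad w_2\text{ has spectrum in }\{|\xi|\gtrsim K\}.
\end{equation}

We now list the terms $F$ of $\NN_\loc$. Conjugation bars are omitted, except in rows 5 and 6. An entry $\beta$ stands for the bound $O(b^\beta)$. The last column refers to $\int_J|{\rm Im}\int F\bar\QQ\,dy|\,d\tau$.
\[
\begin{array}{r|l|c|c|c}
 &F&\mathsf A&\mathsf A^{-1}&\text{flux}\\ \hline
1&\QQ^4W'&0.5&1.45&\text{negligible}\\
2&\QQ^4w_1&1.45&2.4&\text{negligible}\\
3&\QQ^4w_2&2.1&2.1&\text{negligible}\\
4&\QQ^4w_3&2.5&2.5&2.025\\
5&\QQ^3W'^2,\ \QQ^3\bar W'^2&1.5&2.45&\text{negligible}\\
6&(6|W'|^2-G)|\QQ|^2\QQ&2.5&2.5&\text{zero}\\
7&\QQ^3W'e&1.75&2.7&2.2\\
8&\QQ^3W'w&2.45&2.45&2.6\\
9&\QQ^2W'^3&2.5&2.5&\text{negligible}\\
10&\text{other terms of degree}\le1\text{ in }w&2.7&2.7&2.2\\
11&\text{terms of degree}\ge2\text{ in }w&\multicolumn{2}{c|}{2.15\text{ in }\mathsf B}&2.15
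\end{array}
\]
The column $\mathsf A$ follows from $|W'|\lesssim b$, $\|e\|_{H^1}\lesssim b^{1.25}$, $|J|\le1/b$, the bounds for $\nl(w_j)$ and Lemma~\ref{W}(iii). In row 10 the largest term is $\QQ^3ew$.

In rows 1, 2 and 5 the spectrum lies in $|\xi|\gtrsim V$ up to negligible errors, by Lemma~\ref{W}(ii) and \eqref{freq}. This gives the factor $1/V$ in the column $\mathsf A^{-1}$. In row 7 the same factor is obtained by writing the relevant part of $W'$ as the derivative of a function of size $b/V$.

In row 11 the terms of degree $2$, $3$, $4$ in $w$ are bounded respectively by
\[
\nl(w)\|w\|_{L^2L^\infty}\lesssim b^{2.15},\qquad\nl(w)\ns(w)^2,\qquad b^{-1/4}\ns(w)^4 .
\]

The flux is negligible in rows 1, 2, 3, 5 and 9, because there a Schwartz function is integrated against a function with spectrum in $|\xi|\gtrsim K$. In row 4 it is at most $C\ns(w_3)/b$. In rows 7 and 10 it is at most $Cb^{-1/2}\|F\|_{\mathsf A^{-1}}$, and in row 11 at most $C\|F\|_{\mathsf B}$. In row 8, the terms $6|\QQ|^2\QQ\,(W'\bar w+\bar W'w)$ have zero flux. The other terms of that row contain $W'w$ or its conjugate. Their part with $w_1$ is negligible, since both factors have positive frequencies $\gtrsim V$. Their part with $w_2+w_3$ is $O(b\cdot b^{2.1}b^{-1/2})$.

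The image of row 1 under $P_\lo$ is negligible. The table therefore gives
\[
\|P_\lo\NN_\loc\|_{L^1H^1}\lesssim K^2b^{-1/2}b^{2.1}+Kb^{2.15}\lesssim b^{1.5}.
\]
By \eqref{B3} and \eqref{Snorms}, $\|\RR\|_{L^1L^2}\lesssim b^{19}$, and so $\|\RR\|_{L^1H^1}\lesssim b^9$. This proves the first inequality in \eqref{Sest}. For the second we write $a=\QQ+e$. The contribution of $e$ is $O(b^{2.75})$. That of $\QQ$ is read from the last column, because $P_\lo\QQ=\QQ+O(b^\infty)$.
\end{proof}

Let $d\sigma=dt/\ell^2$, which is comparable to $d\tau$, and define $m=(m_1,\dots,m_4)$ by
\[
m_1=\frac{\ell_\sigma}\ell-B,\qquad m_2=\frac{X_\sigma}\ell,\qquad m_3=\theta_\sigma-1,\qquad m_4=B_\sigma-B^2+k_0\Gamma .
\]

\begin{lem}\label{modul}
We have $\|\ep\|_{L^\infty H^1}\lesssim b^{1.35}$ and $\int_J|m|\,d\sigma\lesssim b^{0.25}$. Moreover \eqref{ode} holds.
\end{lem}
\begin{proof}
By \eqref{eqa} and \eqref{Sest}, $\|a(t)\|_2^2-\|a(T)\|_2^2=O(b^{2.025})$. Since $\pair\rho Q=0$, we have $\|\QQ\|_2^2=\|Q\|_2^2+O(b^4)$. Hence
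\begin{equation}\label{mass}
|\pair\ep Q|\lesssim b^{2.025}.
\end{equation}

Insert \eqref{mod} in \eqref{eqa} and put $Y=Q+\Gamma\rho+\ep$. We obtain
\begin{multline*}
iY_\sigma+Y_{\zeta\zeta}-Y+|Y|^4Y+\Gamma|Y|^2Y-iB\mathcal DY+qY\\
=m_1\Big(i\Lambda Y-\frac B2\zeta\phi'Y\Big)+m_2\Big(iY_\zeta-\frac B2\phi'Y\Big)+m_3Y+\tilde\SS .
\end{multline*}
Here $\tilde\SS$ is $\SS$ in the new variables, and
\[
\mathcal D=(\zeta-\phi')\partial_\zeta+\tfrac12(1-\phi''),\qquad
q=-\tfrac12(B\phi)_\sigma+\tfrac12B^2\zeta\phi'-\tfrac14B^2\phi'^2 .
\]
For $|\zeta|\le R$ we have $\mathcal D=0$ and $q=\frac14(k_0\Gamma-m_4)\zeta^2$. Everywhere $|q|+|q'|\lesssim R^2(b^2+|m_4|)$, with $R\sim b^{-0.1}$. The terms of first order in $\Gamma$ cancel by the definition of $\rho$, and $|\Gamma_\sigma|\lesssim b^2(b+|m_1|)$. Therefore
\begin{equation}\label{eqep}
\ep_\sigma=-i\mathsf L\ep+B\mathcal D\ep+m_1\Lambda(Q+\ep)+m_2\partial_\zeta(Q+\ep)+\frac i2Bm_2\zeta Q-im_3Q-\frac i4m_4\zeta^2Q+h,
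\end{equation}
where
\[
\|h\|_{H^1}\lesssim\|\SS\|_{H^1}+b^{2.5}+b(|m_1|+|m_4|)+b^{1.25}|m| .
\]
The term $b^{2.5}$ accounts for the nonlinear terms in $\ep$.

We pair \eqref{eqep} with the four functions in \eqref{orth} and use \eqref{alg}. With $\delta=\|\SS\|_{H^1}+b^{2.5}$, and after absorbing the small multiples of $|m|$, we get
\begin{gather}
|m|\lesssim b^{1.25}+\delta,\qquad|m_1|\lesssim\delta+b|m_4|,\qquad|m_4|\lesssim|\pair\ep Q|+\delta,\label{m1}\\
\pair\ep{iQ'}=-\tfrac14\|Q\|_2^2\,m_2+O(\delta).\label{m2}
\end{gather}
In particular $|m_1|+\|h\|_{H^1}\lesssim\delta$. By \eqref{Sest}, $\int_J\delta\,d\sigma\lesssim b^{1.5}$. So $\int_J|m|\,d\sigma\lesssim b^{0.25}$ and $\int_J|m_4|\,d\sigma\lesssim b^{1.025}$.

Next we differentiate $\mathcal F=\frac12\pair{\mathsf L\ep}\ep$; the computation is justified in $H^1$ by regularization. Since $\mathcal D$ is antisymmetric and vanishes for $|\zeta|\le R$, and since $\phi''\le1$,
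\[
\pair{\mathsf L\ep}{\mathcal D\ep}=\int(1-\phi'')|\ep_\zeta|^2+O(R^{-2}\|\ep\|_{H^1}^2)\ge-CR^{-2}\|\ep\|_{H^1}^2 .
\]
By \eqref{alg} and \eqref{orth}, $\mathsf L\ep$ is orthogonal to $Q'$, $iQ$ and $i\zeta^2Q$, and $\pair{\mathsf L\ep}{\Lambda Q}=-2\pair\ep Q$. By \eqref{m2},
\[
\tfrac12Bm_2\pair{\mathsf L\ep}{i\zeta Q}=\tfrac14B\|Q\|_2^2\,m_2^2+O(b|m_2|\delta)\ge-Cb\delta^2 ,
\]
and, again by \eqref{m2}, this quantity is also bounded below by $-Cb\|\ep\|_2\delta$. The terms $m_1\Lambda\ep$ and $m_2\ep_\zeta$ contribute $O(|m|\|\ep\|_{H^1}^2)$. As $B>0$, we find
\[
\mathcal F_\sigma\ge-C\big((bR^{-2}+|m|)\,b^{2.5}+b^{1.25}\delta\big).
\]
The integral of the right-hand side over $J$ is $O(b^{2.7})$, and $\mathcal F(T)=0$. Hence $\mathcal F\le Cb^{2.7}$. The bound for $\ep$ follows from \eqref{coer} and \eqref{mass}.

Finally, $\dot\ell=(B+m_1)/\ell$, $\dot X=m_2/\ell$ and
\[
\frac d{dt}\frac B\ell=-\frac{k_0G}{\ell^2}+\frac{m_4-Bm_1}{\ell^3}.
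\]
These equations give
\[
|t\dot\pp-\mathsf F(\pp)|\,\frac{dt}t\lesssim(|m_1|+|m_2|+b^{-1}|m_4|)\,d\sigma,
\]
and \eqref{ode} follows.
\end{proof}

\begin{lem}\label{wimp}
We have $\ns(w)\lesssim b^{0.975}$, $\ \nl(w_2)\lesssim b^{2.15}$ and $\ \ns(w_y)+\nl(w_y)\lesssim b^{-102.975}$.
\end{lem}
\begin{proof}
The first bound follows from \eqref{w3} and Lemma~\ref{smooth}(ii), applied with $N=V$ to row 1 of the table and with $N=K$ to the other rows.

By Lemma~\ref{smooth}(i) and (iii), rows 2--11 contribute $O(b^{2.15})$ to $\nl(w_2)$; for row 3 we use the factor $K^{-1}$. There remains the term $2|\QQ|^2\QQ^2\bar W'$ of row 1, which is not resonant. On $I_n$ we may replace $W'$ in it by a fixed smooth piece $W^\flat$ of $W$ with spectrum in $\xi\sim V$. In the original variables let
\[
W^\sharp=(D^2+\varpi(D))^{-1}W^\flat,\qquad Z=2|\QQ|^2\QQ^2\,\overline{W^\sharp},
\]
so that $(i\partial_t+\partial_x^2)\overline{W^\sharp}=-\overline{W^\flat}$. After normalization $W^\sharp=O(bV^{-2})$ and $\partial_yW^\sharp=O(bV^{-1})$, while $\partial_\tau\QQ=O(1+|m|)$ in the Schwartz space. Hence, by Lemma~\ref{modul},
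\[
(i\partial_t+\partial_x^2)Z=-2|\QQ|^2\QQ^2\,\overline{W^\flat}+F'+F'',\qquad
\|F'\|_{\mathsf A^{-1}}\lesssim b^{1/2}V^{-2},\quad\|F''\|_{\mathsf B}\lesssim bV^{-2}.
\]
The response that we are estimating is thus a combination of $P_\hi Z$, of the responses to $P_\hi F'$ and $P_\hi F''$, and of free Schr\"odinger waves of norm $O(bV^{-2})$ issued from the endpoints of $J$. All are $O(b^{2.4})$ in $\nl$. The same argument applies to the source on $I_{n+1}$, and later intervals are negligible by Lemma~\ref{smooth}(iii).

For the last bound we differentiate \eqref{eqw}. The terms in which the derivative falls on $\QQ$, $e$ or $W'$ are $O(b^{-101})$, in $\mathsf B$ if they come from $\NN_\loc$ and in $L^1L^2$ otherwise. They contribute $O(b^{-101.5})$. The remaining terms are linear in $w_y$, and are of three kinds.
\begin{itemize}
\item Terms of $\NN_\loc$ with no other factor $w$ are $O(\nl(w_y))$ in $\mathsf A$. Lemma~\ref{smooth} gains at least $K^{-1/2}=b^{0.025}$.
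\item The other terms of $\NN_\loc$ are $O(b^{0.7}(\ns(w_y)+\nl(w_y)))$ in $\mathsf B$, as in row 11.
\item Terms of $\NN_\infty$ are $O(b^3\ns(w_y))$ in $L^1L^2$. At most $b^{-1/2}$ is lost in passing to $\nl$.
\end{itemize}
Finally, a derivative in the variables of $I_n$ is $\ell_n/\ell_k$ times a derivative in those of $I_k$. So the contributions of the intervals $I_k$, $k\ge n$, form a convergent geometric series.
\end{proof}

\section{Estimates for the remainder}\label{rem}

In this section we return to the original variables and prove

\begin{lem}\label{rimp}
On $J$ we have $\|r\|_{L^\infty\HH}+\|r^+\|_S+\|r^-\|_S\lesssim b^{20.2}$.
\end{lem}

\begin{proof}
\textit{Step 1: the equation.} Put
\[
A_1=W'+\chi_t(a+w),\qquad u_1=\EE A_1,\qquad\tilde A=W'+a+w .
\]
The spectrum of $A_1$ lies in $|\xi|\le2t^{-2/5}$. The normalized $H^1$ norm of $\tilde A$ is $O(b^{-103})$, and $\chi_t$ cuts at a normalized frequency larger than $t^{0.099}$. Recall that $b^{-1}\sim t^{\eta}$ with $\eta=10^{-5}$. By Bernstein's inequality, the functions
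\[
(\varpi(D)-D^2)\chi_t(a+w),\qquad(\partial_t\chi_t)(a+w),\qquad f(A_1)-\chi_tf(\tilde A)
\]
are all $O(t^{-1/20})$ in $L^1(J,L^2)$. By \eqref{Snorms}, $f(u_0)-f(u_1)$ is $O(b^{36})$ in $L^1L^2$. The sum of \eqref{eqa} and \eqref{eqw} is
\[
i(a+w)_t+(a+w)_{xx}+f(\tilde A)=\RR,
\]
and $\chi_t\RR=\RR$. So \eqref{half}, \eqref{E1} and \eqref{E2} give
\[
(\partial_t\mp i\Omega)r^\pm=\pm\frac i{2\Omega}\Big[(1-\Pi^\pm)\big(f(u)-f(u_0)\big)+(1-P_0^\pm)f(u_1)+g^\pm\Big],
\]
where $\Pi^+=\Pi$, $P_0^+=P_0$, $\Pi^-=P_0^-=0$ and $\|g^\pm\|_{L^1L^2}\lesssim b^{36}$.

The second term in the bracket is removed by the corrector
\[
r_c^\pm=\pm\frac1{2\Omega}(\omega_*\mp\Omega)^{-1}(1-P_0^\pm)f(u_1).
\]
Since $f(u_1)$ only has frequencies $\lambda$ close to $\lambda_*$, we have $|\omega_*\mp\Omega|\gtrsim\Omega\gtrsim1$ on the spectrum of $(1-P_0^\pm)f(u_1)$. By the Sobolev inequality, $r_c$ is $O(t^{-1/2})$ in $L^\infty\HH$ and in $S$. Moreover
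\[
(\partial_t-i\omega_*)u_1=\EE\big(\partial_tA_1+\tfrac c\kappa\partial_xA_1\big).
\]
The derivative $\partial_x$ gains $t^{-2/5}$, and $\partial_tA_1$ is smaller, by the equations of $W$ and $a+w$. With the $H^1$ bound for $\tilde A$ this yields
\begin{equation}\label{slow}
\int_J\|(\partial_t-i\omega_*)f(u_1)\|_2+\|u_1\|_\infty^3\|(\partial_t-i\omega_*)u_1\|_\infty\,dt\lesssim t^{-1/3}.
\end{equation}
It is therefore enough to estimate $\tilde r=r-r_c$, which satisfies $\|\tilde r(T)\|_\HH\lesssim T^{-1/2}$ and
\begin{equation}\label{eqr}
(\partial_t\mp i\Omega)\tilde r^\pm=\pm\frac i{2\Omega}\big[(1-\Pi^\pm)\VV\tilde r+\tilde g^\pm\big],\qquad\|\tilde g^\pm\|_{L^1L^2}\lesssim b^{30}.
\end{equation}
Here $\VV\psi=3|u_1|^4\psi+2|u_1|^2u_1^2\bar\psi$. The terms of higher order in $r$ have been included in $\tilde g^\pm$, by \eqref{B3} and \eqref{Snorms}. The operator $\VV$ is symmetric and non-negative for the real scalar product.

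We split $\tilde r=r_\lo+r_\hi$, where $r_\lo^+$ is the spectral projection of $\tilde r^+$ on $\Omega\le2\omega_*$, and $r_\lo^-$ is that of $\tilde r^-$ on $\Omega\le\omega_*/2$.

\medskip\noindent\textit{Step 2: low frequencies.} These waves cross the soliton transversally. By \eqref{vel}, $|\omega_m'(\lambda)|=c$ only if $|\lambda|=(2m+1)\lambda_*$, and then $\omega_m=(2m+1)\omega_*$. So on the spectrum of $r_\lo^\pm$ we have
\[
|\lambda|\lesssim(m+1)^{-1},\qquad|\pm\omega_m'(\lambda)-c|\gtrsim m+1,
\]
except for the sign $+$, $m=0$ and $\lambda$ near $\lambda_*$. There, on the support of the symbol of $1-\Pi$, we have $|\omega_0'-c|\gtrsim b^{-10}/\ell_n$.

Let $F$ be a source supported in $J$, written in the variables $(t,z,x)$. Its contribution to $\Omega r^\pm_\lo$ has a spherical transform bounded by
\[
C\iint\big|(\mathcal F_tF)(\pm\omega_m(\lambda)-c\lambda,z,x)\big|\,dz\,dx,
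\]
where $\mathcal F_t$ is the Fourier transform in time, and $F$ is restricted to the interval of integration in Duhamel's formula. For fixed $m$ and fixed sign of $\lambda$, the map $\lambda\mapsto\pm\omega_m-c\lambda$ is at most two-to-one. We apply Minkowski's inequality, change variables and use Plancherel's theorem. The sum over $m$ converges like $\sum(m+1)^{-2}$. So the contribution of $(1-\Pi^\pm)F$ to $\|r_\lo\|_\HH$ is at most
\begin{equation}\label{trans}
Cb^5\,\ell_n^{1/2}\|F\|_{L^1_{z,x}L^2_t}.
\end{equation}
The product $\ell_n^{1/2}\|F\|_{L^1_{z,x}L^2_t}$ is the normalized $L^1_{z,y}L^2_\tau$ norm of $F$.

Expand $\VV$ according to $A_1=\chi_t\QQ+\chi_te+W'+\chi_tw$. Consider a monomial with at least one factor $\QQ$ and at most one factor $w$. It decays rapidly in $y$ and $z$, and its normalized $L^{10/3}L^{5/2}$ norm is $O(b^{-0.3})$, with any polynomial weight. By H\"older's inequality, \eqref{trans} and \eqref{B3}, it contributes $O(b^{24.7})$. Every other monomial is $O(b^{1.5})$ in $L^{5/4}L^{5/2}$, by \eqref{Snorms}. Its product with $\tilde r$ is therefore $O(b^{21.5})$ in $L^1L^2$. Summing over the later intervals we obtain
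\begin{equation}\label{rlo}
\|r_\lo\|_{L^\infty(J,\HH)}\lesssim b^{21.5}.
\end{equation}

\medskip\noindent\textit{Step 3: high frequencies.} For fixed $z$, the Fourier transform in $s$ of $r_\lo^\pm$ has bounded support. By the Cauchy--Schwarz inequality it is at most
\[
C\Big(\sum_m\omega_m^2|\hat r_\lo^\pm(m,\lambda)|^2|\lambda|\Big)^{1/2}\log^{1/2}(2+|\lambda|^{-1}).
\]
The Hausdorff--Young inequality gives $\|r_\lo\|_{L^\infty_zL^q_s}\le C_q\|r_\lo\|_\HH$ for every $q>2$. We take $1/q=1/2-1/\varrho$ with $\varrho=10^7$. Since $\|A_1\|_2\lesssim1$ and $\int_J\|A_1\|_\infty^4dt\lesssim b^{-1}$,
\[
\|\VV r_\lo\|_{L^1L^2}\lesssim b^{21.5}\int_J\|A_1\|_\infty^{4-2/\varrho}\,dt\lesssim b^{20.4}.
\]

Now consider the energy of $r_\hi$ in the frame rotating at frequency $\omega_*$:
\[
\mathcal K=\sum_\pm\pair{\Omega(\Omega\mp\omega_*)r_\hi^\pm}{r_\hi^\pm}+\tfrac12\pair{\VV r_\hi}{r_\hi}.
\]
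By the choice of the spectral projections, $\mathcal K\sim\|r_\hi\|_\HH^2\gtrsim\|r_\hi\|_2^2$. The operator $\Pi$ does not appear in the equation of $r_\hi$. If we omit $\VV r_\lo$ and $\tilde g$, the functions $\psi^\pm=e^{-i\omega_*t}r_\hi^\pm$ satisfy
\[
\partial_t\psi^\pm=\pm\frac i{2\Omega}\big[2\Omega(\Omega\mp\omega_*)\psi^\pm+\tilde\VV(\psi^++\psi^-)\big],
\]
followed by the spectral projection. Here $\tilde\VV$ is $\VV$ with $u_1$ replaced by $e^{-i\omega_*t}u_1$. The bracket is the gradient of $\mathcal K$, and $i/\Omega$ is antisymmetric. Hence
\[
|\dot{\mathcal K}|\lesssim\|u_1\|_\infty^3\|(\partial_t-i\omega_*)u_1\|_\infty\,\mathcal K+\big(\|\VV r_\lo\|_2+\|\tilde g^+\|_2+\|\tilde g^-\|_2\big)\mathcal K^{1/2}.
\]
Gronwall's lemma and \eqref{slow} give $\|r_\hi\|_{L^\infty(J,\HH)}\lesssim b^{20.4}$.

\medskip\noindent\textit{Step 4: the Strichartz norm.} By \eqref{Snorms} we can divide $J$ into $O(1/b)$ intervals on which $\|u_1\|_S$ is smaller than a fixed small constant. On each of them, \eqref{str} applied to \eqref{eqr} gives $\|\tilde r^\pm\|_S\lesssim b^{20.4}$. Summing the fifth powers we get $\|\tilde r^\pm\|_{S(J)}\lesssim b^{20.2}$.
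\end{proof}

Lemmas~\ref{modul}, \ref{wimp} and~\ref{rimp} prove Proposition~\ref{boot}.

\section{Construction of the solution}\label{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
\textit{Choice of the parameters.} The differential of $\mathsf F$ at $0$ has as eigenvalues $-\alpha$ and the two roots of $\mu^2-\eta\mu-3\alpha(1-\alpha)$, which are close to $\pm\sqrt3/2$. In a basis of eigenvectors we write $\pp=(\pp_-,p_+)$, where $\pp_-\in\R^2$ corresponds to the negative eigenvalues. We take $p_+(T)=0$, let $\pp_-(T)$ vary in the disc of radius $T^{-\eta/50}$, and put
\[
\tilde\pp(t)=\pp(T)-\int_t^T\mathsf F(\pp)\,\frac{dt'}{t'} .
\]
Under the hypotheses of Proposition~\ref{boot}, $\pp-\tilde\pp=O(t^{-\eta/40})$ by \eqref{ode}, and $|\pp|^2\lesssim t^{-\eta/30}$. Thus
\begin{equation}\label{lin}
t\frac{d\tilde\pp}{dt}=\mathsf F'(0)\tilde\pp+O(t^{-\eta/40}).
\end{equation}
Integrating from $T$ we get $|\tilde p_+|\lesssim t^{-\eta/40}$. So, as long as
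\begin{equation}\label{trap}
|\tilde\pp_-(t)|\le t^{-\eta/50},
\end{equation}
the bound \eqref{B1} is improved as well. By continuity, the solution extends backwards and satisfies \eqref{B1}--\eqref{B3} until either $t=t_0$ or equality holds in \eqref{trap}.

At a time of equality, \eqref{lin} shows that $t^{\eta/50}|\tilde\pp_-|$ has a strictly negative derivative. Suppose that equality is reached in $[t_0,T]$ for every choice of $\pp_-(T)$. Then the largest such time depends continuously on $\pp_-(T)$, and it equals $T$ on the boundary of the disc. The value of $\tilde\pp_-/|\tilde\pp_-|$ at that time gives a retraction of the disc onto its boundary, which is impossible. Hence for every $T$ there is a solution $u_T$ which satisfies \eqref{B1}--\eqref{B3} on $[t_0,T]$.

\medskip\noindent\textit{Passage to the limit.} The solutions $u_T$ are uniformly bounded in $L^\infty\HH$, and in $S(J)$ for each compact $J\subset[t_0,+\infty)$. Along a sequence $T\to\infty$ they converge locally in $L^2$, and $(u_T,\partial_tu_T)(t)$ converges weakly in $\HH$ for every $t$. The limit $u$ solves the equation in the sense of distributions, and $f(u)\in L^1(J,L^2)$. So $u$ is a solution on $[t_0,+\infty)$.

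Put $U_*(t)=\EE\chi_t\big(t^{-\alpha/2}Q(\cdot/t^\alpha)\big)$, and let $\theta_T$ be the phase in \eqref{mod}. By \eqref{ansatz} and \eqref{B1}--\eqref{B3},
\[
\big\|\Omega\big(u_T^+-v-e^{i\theta_T(t)}U_*\big)(t)\big\|_2+\|\Omega u_T^-(t)\|_2\lesssim t^{-\eta/60}.
\]
For each fixed $t$ we pass to a subsequence along which $e^{i\theta_T(t)}$ converges. The same inequality then holds for $u$, with some phase $\theta_\infty(t)$. The spectrum of $U_*$ concentrates at $(m,\lambda)=(0,\lambda_*)$. So we obtain the asymptotics of the theorem, with $\theta=\theta_\infty+\omega_*t$.

\medskip\noindent\textit{The energy.} By Lemma~\ref{W}(i), $\|v\|_6\to0$, and $v$ and $U$ are asymptotically orthogonal in $\HH$. Also $\|U\|_6\to0$. Therefore
\[
E(u)-E'=\omega_*^2\|U\|_2^2=\omega_*^2\,\nu^2\kappa\,\frac\pi{2\lambda_*}\,\|Q\|_2^2=\frac{3\pi^2}2\,\frac{\omega_*}{\lambda_*}.
\]

\medskip\noindent\textit{Failure of scattering.} We have
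\[
\|U_*\|_2\sim1,\qquad\|\Omega^{-1}U_*\|_2\lesssim1,\qquad\|U_*\|_{10/9}\lesssim t^{2\alpha/5}.
\]
Let $\psi$ be any function such that $\|\Omega(u-v-\psi)(t)\|_2\to0$. Then $|\int\psi\,\overline{U_*}|\gtrsim1$ for large $t$. Hence $\|\psi(t)\|_{10}^5\gtrsim t^{-2\alpha}$, which is not integrable at infinity because $\alpha<1/2$.

Taking $\psi=u-v$ and applying \eqref{str} to $v$, we see that $u\notin S([t_0,+\infty))$. If $u$ scattered to a free wave $v_+$, we could take $\psi=v_+-v$, and this would contradict \eqref{str}.\qed

\section{About the sharpness of the result}\label{sharp}

Let $E_c$ be the supremum of the numbers $E$ such that all solutions of \eqref{cau} with energy less than $E$ are global and scatter. Proposition~\ref{small} and Corollary~\ref{cor} give
\[
0<E_c\le\frac{3\pi^2}2,
\]
whereas the corresponding number for $\R^3$ is infinite. The upper bound is the infimum over $\lambda_*$ of the energies of the solitary waves $U$. We do not know whether it is the exact value of $E_c$.

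The exponent $5$ plays two roles here. It is energy-critical at small scales, where $\H_1$ looks like $\R^3$. It is also mass-critical for the one-dimensional dispersion along the centre, and for this reason $U$ can widen without changing its energy. The same coincidence places the pair $(5,10)$ at a vertex of the admissible region of \cite{FMV}.

\medskip\noindent\textbf{Final remarks.} Our solutions are complex-valued, and we have constructed them only in the energy class. The first restriction is used in the proof. One has $\omega_m((2m+1)\lambda_*)=(2m+1)\omega_*$, with the same group velocity $c$ for all $m$. So every odd harmonic of a real wave packet is resonant, and the envelope equation becomes an infinite system. Whether scattering also fails for real-valued solutions remains open.

\begin{thebibliography}{99}
\bibitem{BG} H. Bahouri, P. G\'erard, High frequency approximation of solutions to critical nonlinear wave equations, Amer. J. Math. 121 (1999), 131--175.
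\bibitem{BGX} H. Bahouri, P. G\'erard, C.-J. Xu, Espaces de Besov et estimations de Strichartz g\'en\'eralis\'ees sur le groupe de Heisenberg, J. Anal. Math. 82 (2000), 93--118.
\bibitem{BS} H. Bahouri, J. Shatah, Decay estimates for the critical semilinear wave equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 15 (1998), 783--789.
\bibitem{CK} M. Christ, A. Kiselev, Maximal functions associated to filtrations, J. Funct. Anal. 179 (2001), 409--425.
\bibitem{CMM} R. C\^ote, Y. Martel, F. Merle, Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations, Rev. Mat. Iberoam. 27 (2011), 273--302.
\bibitem{DH} M. Del Hierro, Dispersive and Strichartz estimates on H-type groups, Studia Math. 169 (2005), 1--20.
\bibitem{FMV} G. Furioli, C. Melzi, A. Veneruso, Strichartz inequalities for the wave equation with the full Laplacian on the Heisenberg group, Canad. J. Math. 59 (2007), 1301--1322; arXiv:math/0502497. Statements are numbered as in the arXiv version.
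\bibitem{Ga} L. Gassot, Radially symmetric traveling waves for the Schr\"odinger equation on the Heisenberg group, Pure Appl. Anal. 2 (2020), 739--794.
\bibitem{Gr} M. Grillakis, Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity, Ann. of Math. 132 (1990), 485--509.
\bibitem{HP} Z. Hani, B. Pausader, On scattering for the quintic defocusing nonlinear Schr\"odinger equation on $\R\times\mathbb T^2$, Comm. Pure Appl. Math. 67 (2014), 1466--1542.
\bibitem{JLR} J. Jendrej, A. Lawrie, C. Rodriguez, Dynamics of bubbling wave maps with prescribed radiation, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022), 1135--1198.
\bibitem{Ka} L. Kapitanski, Global and unique weak solutions of nonlinear wave equations, Math. Res. Lett. 1 (1994), 211--223.
\bibitem{KPV} C. Kenig, G. Ponce, L. Vega, Small solutions to nonlinear Schr\"odinger equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993), 255--288.
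\bibitem{KSV} R. Killip, B. Stovall, M. Visan, Scattering for the cubic Klein--Gordon equation in two space dimensions, Trans. Amer. Math. Soc. 364 (2012), 1571--1631.
\bibitem{LOS} A. Lawrie, S.-J. Oh, S. Shahshahani, Profile decompositions for wave equations on hyperbolic space with applications, Math. Ann. 365 (2016), 707--803.
\bibitem{LMR} S. Le Coz, Y. Martel, P. Rapha\"el, Minimal mass blow up solutions for a double power nonlinear Schr\"odinger equation, Rev. Mat. Iberoam. 32 (2016), 795--833.
\bibitem{LS} H. Liu, M. Song, Strichartz inequalities for the wave equation with the full Laplacian on H-type groups, Abstr. Appl. Anal. (2014).
\bibitem{Me} F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity, Comm. Math. Phys. 129 (1990), 223--240.
\bibitem{RS} P. Rapha\"el, J. Szeftel, Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS, J. Amer. Math. Soc. 24 (2011), 471--546.
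\bibitem{SS} J. Shatah, M. Struwe, Well-posedness in the energy space for semilinear wave equations with critical growth, Internat. Math. Res. Notices (1994), 303--309.
\bibitem{W} M. I. Weinstein, Modulational stability of ground states of nonlinear Schr\"odinger equations, SIAM J. Math. Anal. 16 (1985), 472--491.
\bibitem{ZDP} V. Zakharov, F. Dias, A. Pushkarev, One-dimensional wave turbulence, Phys. Rep. 398 (2004), 1--65.
\end{thebibliography}
\end{document}
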